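# The quilted Atiyah–Floer conjecture in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the quilted Atiyah–Floer conjecture for $\mathrm{PU}(r)$, for all $r\ge2$, including its chain-level form. For sufficiently long necks, the natural bijection of generators is an isomorphism from the instanton Floer complex to the symplectic Floer complex over $\mathbb F_2$. The proof assigns to each regular holomorphic strip a multiplicity, which counts nearby instantons, and shows that this multiplicity is invertible.

## 1. Introduction

Let $Y$ be a closed connected oriented 3-manifold. Let $f:Y\to S^1$ be a *broken circle fibration*, that is, a homotopically nontrivial Morse function with connected fibres. Let $Q\to Y$ be a $\mathrm{PU}(r)$-bundle induced from a $\mathrm U(r)$-bundle whose degree on the fibres is prime to $r$.

These data determine two relatively $\mathbb Z/4$-graded vector spaces over $\mathbb F_2$:

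* the instanton Floer cohomology $HF_{\rm inst}(Y,f,Q)$ [KM, D1];
* the quilted Floer cohomology $HF_{\rm symp}(Y,f,Q)$ of Wehrheim and Woodward [WW].

The *quilted Atiyah–Floer conjecture* [D1, §4] asserts that they are naturally isomorphic. Its chain-level version asks for a natural quasi-isomorphism. Duncan constructed a bijection $\Psi$ between the generators [D1, Theorem 4.2]. Following Atiyah [At], he proposed that $\Psi$ is itself a chain map for a degenerating family of metrics $g_\epsilon$.

### Previous results

* For $r=2$ and mapping tori, the isomorphism is due to Dostoglou and Salamon [DS].
* For $r=2$, Daemi, Fukaya and Lipyanskiy [DFL] proved the Atiyah–Floer isomorphism, over $\mathbb Z$, for admissible splittings with embedded Lagrangians. Their map counts solutions of a mixed equation.
* For framed $\mathrm{SO}(3)$ homology, Wuebben [Wu] proved that such isomorphisms commute with cobordism maps. His proof includes a collapsing theorem for the mixed equation.
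* For general $r$, Duncan proved that $\Psi$ preserves gradings [D2], and proved compactness results as $\epsilon\to0$ [D3].

Related work includes Xu's compactness theorem [X] and the framework for adiabatic limits of Bottman and Wehrheim [BW]. To my knowledge, the conjecture was open for every $r\ge3$. The assertion that $\Psi$ is a chain map was open even for $r=2$ when $f$ has critical points.

### New results

The terms in the following theorem are defined in §2.

**Theorem A.** *Let $r\ge2$, and let $(g,h)$ be a metric and a Hamiltonian that are regular for symplectic Floer theory. There is $\epsilon_0>0$ with the following property. For every $\epsilon\in(0,\epsilon_0)$, and every regularizing perturbation $h'$ that is sufficiently small (depending on $\epsilon$), the map*
$$\Psi:CF_{\rm inst}(g_\epsilon,h+h')\longrightarrow CF_{\rm symp}(g,h)$$
*is an isomorphism of relatively $\mathbb Z/4$-graded complexes over $\mathbb F_2$. The induced isomorphism on cohomology commutes with continuation maps, and so is independent of $g,h,\epsilon,h'$.*

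**Corollary B.** *The quilted Atiyah–Floer conjecture and its chain-level version hold for all $r\ge2$ and all $(Y,f,Q)$.*

For mapping tori, this gives the Dostoglou–Salamon isomorphism over $\mathbb F_2$ in every rank. For $Y=Y_0\#T^3$, with $Y_0$ arbitrary, it identifies the torus-summed invariant of [WW, Definition 4.4.1] with rank $r$ instanton cohomology, as predicted there.

The coefficients are $\mathbb F_2$ throughout, as in the conjecture. We prove equality of counts, and do not claim a bijection of moduli spaces.

### Method

Adiabatic limit theorems are usually proved by Newton iteration with estimates uniform in $\epsilon$. We use a degree argument instead.

Weak compactness suffices to define the number $m(u)\in\mathbb F_2$ of instantons near a regular strip $u$. This number is invariant under deformation of the equation, and multiplicative under gluing. Once we allow $s$-dependent Hamiltonians and finitely many parameters and constraints, the reversed homotopy class also contains a regular solution $\bar u$. The glued strip $u\#\bar u$ deforms to a constant strip, which has multiplicity one. Hence $m(u)m(\bar u)=1$.

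The standard results of Floer theory that we use are stated in §2 and §4. They are applied only at a fixed value of $\epsilon$.

## 2. The two complexes

Put $I=[0,1]$. Cutting along regular fibres of $f$ gives
$$Y=N\cup(I\times\Sigma),$$
where $\Sigma$ is a union of fibres and $N$ is a disjoint union of elementary cobordisms. If some fibre is a sphere, there are no flat connections and both theories vanish. We exclude this case.

All metrics $g$ equal $dt^2+g_\Sigma$ on $I\times\Sigma$. Set
$$g_\epsilon=dt^2+\epsilon^2g_\Sigma\ \text{ on }I\times\Sigma,\qquad g_\epsilon=\epsilon^2g\ \text{ on }N.$$
Up to scale, this is the smooth Riemannian manifold obtained from $N$ by attaching a neck of length $1/\epsilon$. On the neck we write connections as $a=\alpha(t)+\psi(t)\,dt$.

Write $\mathcal G_0(\Sigma)$ and $\mathcal G_0(N)$ for the identity components of the gauge groups. Let $\mathcal G$ be the group of gauge transformations of $Q$ whose restrictions to $\Sigma$ lie in $\mathcal G_0(\Sigma)$. Their restrictions to $N$ lie in $\mathcal G_0(N)$. We use the following facts; see [WW, §3] and [D1, §§2–3].

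**(F1)** The group $\mathcal G_0(\Sigma)$ acts freely on the flat connections over $\Sigma$. The quotient $M$ is a compact, connected, simply connected, monotone symplectic manifold. Its tangent spaces are $H^1_\alpha(\Sigma)$, and $\omega(\xi,\eta)=\int_\Sigma\langle\xi\wedge\eta\rangle$. The Hodge star on harmonic forms gives a compatible complex structure $J$.

**(F2)** The flat connections over $N$, modulo $\mathcal G_0(N)$, form a compact manifold with tangent spaces $H^1_a(N)$. Restriction to $\partial N$ embeds it as a connected, simply connected Lagrangian $L\subset M\times M^-$.

**(F3)** Normalize the Chern–Simons functional by $d\,CS_a(v)=\int_Y\langle F_a\wedge v\rangle$. There is $\tau>0$ with the following property. If one endpoint of a path between nondegenerate critical points is changed by an element of $\mathcal G$, then the drop of $CS$ changes by $j\tau$ and the index changes by $4j$, for some $j\in\mathbb Z$.

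### Hamiltonians

Fix a $\mathrm U(r)$-lift of $Q$ and a connection on its determinant. For an immersed annulus $\gamma:S^1\times(-1,1)\to\Sigma$ and $\beta\in C_c^\infty((-1,1),\mathbb C)$, consider the $\mathcal G_0(\Sigma)$-invariant function
$$\alpha\longmapsto \operatorname{Re}\int\beta(y)\operatorname{tr}\operatorname{hol}_{\gamma(\cdot,y)}(\alpha)\,dy .$$
Traces separate points and tangent vectors of $M$. Hence finitely many of these functions, $\iota=(\iota_1,\dots,\iota_n)$, embed $M$ in $\mathbb R^n$. We identify $M$ with its image.

The functions $\iota_j$ are bounded. Their $L^2$-gradients $\nabla\iota_j(\alpha)$ are bounded in $L^\infty$, uniformly in $\alpha$, and are Lipschitz from $L^p$ to $L^p$ [K, §3], [KM, §3.2]. Gauge invariance gives $d_\alpha^*\nabla\iota_j(\alpha)=0$.

A *Hamiltonian* is a smooth function $h:I\times\mathbb R^n\to\mathbb R$ vanishing for $t$ near $\partial I$. Write $\nabla^Mh$ for the gradient of its restriction to $M$, with respect to $\omega(\cdot,J\cdot)$. We will use the following elementary fact repeatedly.

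**(L)** For $m\in M$ and $\eta\in T_mM$, there is a unique $e\in T_mM\subset\mathbb R^n$ such that $w\mapsto e\cdot w$ has gradient $\eta$ at $m$. It depends smoothly on $m$, $\eta$ and the metric.

### The symplectic complex

Let $\mathcal P$ be the space of paths $x:I\to M$ with $(x(0),x(1))\in L$. A *chord* is a path in $\mathcal P$ with $J\dot x=\nabla^Mh(t,x)$. The complex $CF_{\rm symp}(g,h)$ is generated by the chords. Its differential counts index one solutions of
$$\partial_su+J\partial_tu=\nabla^Mh(t,u),\qquad (u(s,0),u(s,1))\in L,\tag{1}$$
modulo translation.

The pair $(g,h)$ is *regular* if all chords are nondegenerate and all finite-energy solutions have surjective linearization. For fixed $g$, this holds for generic $h$. This is the transversality theorem of [FHS, Theorem 5.1(ii)], whose proof perturbs only at interior points of the domain.

If $h$ is a sum of Hamiltonians on the factors of $M$, this complex is by definition the quilted Floer complex. In general it is a monotone Lagrangian Floer complex for $L$ and the diagonal. Continuation maps identify its cohomology with $HF_{\rm symp}(Y,f,Q)$ [Fl, Oh].

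### The instanton complex

Put
$$\mathcal L_h(a)=CS(a)-\int_0^1h\big(t,\iota(\alpha(t))\big)\,dt ,$$
and suppose that its critical points are nondegenerate. A *regularizing perturbation* $h'$ is a $\mathcal G$-invariant holonomy perturbation that vanishes near the critical points, creates no new ones, and makes all gradient trajectories for $g_\epsilon$ regular. Arbitrarily small ones exist [Do, §5.5], [KM, §3]. The usual argument applies because $\mathcal G$ acts freely near the critical points.

The complex $CF_{\rm inst}(g_\epsilon,h+h')$ is generated by the critical points modulo $\mathcal G$. Its differential counts index one trajectories of the perturbed functional, modulo translation. Its cohomology is $HF_{\rm inst}(Y,f,Q)$.

## 3. Generators and indices

The two lemmas in this section are versions of results in [D1, D2]. We prove them in the form that we need.

**Lemma 1.** *The map $\Psi(a)(t)=[\alpha(t)]$ is a bijection from the critical points of $\mathcal L_h$ modulo $\mathcal G$ to the chords. It identifies the kernel of the Hessian of $\mathcal L_h$, modulo gauge, with the kernel of the linearized chord equation.*

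*Proof.* Let $X_t=-*\nabla(h_t\circ\iota)$. This vector field is equivariant, is tangent to the flat connections, and covers $-J\nabla^Mh_t$. The critical point equations are
$$F_a|_N=0,\qquad F_{\alpha(t)}=0,\qquad \partial_t\alpha-d_\alpha\psi=X_t(\alpha).$$
Thus a critical point gives a chord.

Conversely, let $x$ be a chord. Choose a flat connection near $N$ with boundary classes $x(0)$ and $x(1)$. Since $\mathcal G_0(\Sigma)$ is connected, its slices extend to a lift $\alpha(t)$ of $x$. The form $\partial_t\alpha-X_t(\alpha)$ is exact, so it equals $d_\alpha\psi$ for a unique $\psi$. This gives a critical point over $x$.

Two critical points over $x$ differ by a unique element of $\mathcal G_0(N)$ on $N$, and by a unique element of $\mathcal G_0(\Sigma)$ on each slice. By uniqueness, these fit together to an element of $\mathcal G$.

For the linear statement, trivialize over the neck so that $\psi=0$. The kernel consists of forms $v$, equal to $\xi+\phi\,dt$ on the neck, such that
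$$d_av|_N=0,\qquad d_\alpha\xi=0,\qquad \partial_t\xi-DX_t(\alpha)\xi=d_\alpha\phi .$$
For a path of closed forms $\xi$, the last equation is solvable exactly when $\zeta=[\xi]$ solves the linearized Hamiltonian equation. The solution $\phi$ is then unique. By (F2), it follows that $v\mapsto\zeta$ maps onto the solutions with boundary values in $TL$.

If $\zeta=0$, then $v|_N$ is exact by (F2), and each $\xi(t)$ is exact. The unique primitives fit together to a section $\eta$ with $v=d_a\eta$. ∎

We henceforth identify critical points with chords. Let $x^\pm$ be nondegenerate chords of Hamiltonians $h^\pm$. For a path of connections, or a strip, from $x^-$ to $x^+$, define
$$\kappa(a)=\mathcal L_{h^-}(a^-)-\mathcal L_{h^+}(a^+),\qquad
\kappa(u)=\int u^*\omega-\int_0^1h^-(t,x^-)\,dt+\int_0^1h^+(t,x^+)\,dt .$$
Let $\operatorname{ind}$ denote the Fredholm index of the linearized flow equation. Both $\kappa$ and $\operatorname{ind}$ are homotopy invariants, independent of the metrics, and additive under concatenation.

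**Lemma 2.** *For fixed $x^\pm$, the values of $\kappa$ in both theories lie in one coset of $\tau\mathbb Z$. There is a constant $C(x^-,x^+)$, the same in both theories, such that*
$$\operatorname{ind}=4\kappa/\tau+C(x^-,x^+).\tag{2}$$

*Proof.* For connections this is (F3). It therefore suffices to find, for each strip $u$, a path of connections with the same $\kappa$ and the same index.

After a homotopy, $u$ is independent of $s$ for $|s|\ge1$, and independent of $t$ near $\partial I$. By (L), there is a path of Hamiltonians $h_s$ from $h^-$ to $h^+$ such that $u(s,\cdot)$ is a chord of $h_s$. Let $a(s)$ be a smooth path of corresponding critical points. The forms $\partial_s\alpha$ and $\partial_t\alpha-d_\alpha\psi$ are closed, and represent $\partial_su$ and $\partial_tu$. Hence
$$\frac d{ds}CS(a(s))=-\int_0^1\omega(\partial_su,\partial_tu)\,dt ,$$
and so $\kappa(a)=\kappa(u)$.

In both theories the index is the spectral flow of the Hessians [RS], using the extended Hessian in gauge theory. Fix a nonzero bump function $\beta\ge0$ on $(0,1)$, and put
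$$h_{s,\mu}(t,w)=h_s(t,w)-\tfrac\mu2\,\beta(t)\,|w-u(s,t)|^2,\qquad \mu\in\mathbb R.$$
Both $u(s,\cdot)$ and $a(s)$ remain critical. By Lemma 1, the two Hessians have isomorphic kernels at every $(s,\mu)$.

On either kernel, the $\mu$-derivative of the Hessian is the form $\int\beta|\zeta|^2dt$. It is positive definite, because a nonzero solution $\zeta$ of a linear ODE vanishes nowhere. Thus, for each $s$, the degenerate values of $\mu$ are discrete. Each contributes the dimension of the kernel to the spectral flow in the $\mu$-direction.

By compactness, we can deform $[-1,1]\times\{0\}$, relative to its endpoints, to a staircase whose horizontal segments contain no degenerate points. The two spectral flows agree on every segment of the staircase. ∎

## 4. Auxiliary problems

A *problem* $\mathfrak p$, with $k$ parameters and $l$ constraints, consists of the following.

* A smooth path of metrics $g_s$, and a smooth function $h(\lambda,s,t,w)$ on $\mathbb R^k\times\mathbb R\times I\times\mathbb R^n$. For $\pm s\ge K$ they equal fixed *ends* $(g^\pm,h^\pm)$, where $h^\pm$ are Hamiltonians with nondegenerate chords. For $|s|<K$, the function $h$ need not vanish near $\partial I$.
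* An affine constraint $c(\lambda,w)=c_0+G\lambda+\iint\varphi(s,t)w(s,t)\,ds\,dt\in\mathbb R^l$. Here $\varphi$ is smooth, matrix-valued, and supported in $|s|\le K$.

A *family* of problems is a smooth family over a compact interval, with fixed ends and a common $K$. If the positive end of $\mathfrak p$ is the negative end of $\mathfrak p'$, we form $\mathfrak p\#_R\mathfrak p'$ for large $R$. This problem has $\mathfrak p$ centred at $s=-R$ and $\mathfrak p'$ centred at $s=R$, and retains both sets of parameters and constraints.

Let $\mathcal S_0(\mathfrak p)$ be the set of pairs $z=(\lambda,u)$ such that $u$ solves (1) with coefficients $g_s$ and $h(\lambda,s,\cdot,\cdot)$, the constraint $c(\lambda,u)=0$ holds, and
$$E(z)=\iint|\partial_su|^2<\infty.$$
In this case put $w=u$ and $\chi_0=1$.

For $\epsilon>0$, fix a cutoff $\chi_\epsilon:I\to[0,1]$ that vanishes near $\partial I$ and equals one on $[\epsilon,1-\epsilon]$. We always take $\epsilon$ small enough that $\chi_\epsilon h^\pm=h^\pm$. For a path of connections $a(s)$, put $w(s,t)=\iota(\alpha(s,t))$. The downward gradient equation of $\mathcal L_{\chi_\epsilon h}$ for the metric $(g_s)_\epsilon$ is
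$$\begin{aligned}
\partial_s\alpha+*(\partial_t\alpha-d_\alpha\psi)&=\chi_\epsilon\sum_j\partial_{w_j}h(\lambda,s,t,w)\,\nabla\iota_j(\alpha),\\
\partial_s\psi+\epsilon^{-2}*F_\alpha&=0,\\
\partial_sa+\epsilon^{-1}*F_a&=0\quad\text{on }N .
\end{aligned}\tag{3}$$
Stars and norms refer to $g_s$. This is a perturbed anti-self-duality equation in temporal gauge. Its energy is
$$E(z)=\iint\Big(\|\partial_s\alpha\|^2_{L^2(\Sigma)}+\epsilon^{-2}\|F_\alpha\|^2_{L^2(\Sigma)}\Big)ds\,dt+\epsilon^{-1}\int\|F_a\|^2_{L^2(N)}\,ds.\tag{4}$$
Let $\mathcal S_\epsilon(\mathfrak p)$ be the set of finite-energy solutions $z=(\lambda,a)$ with $c(\lambda,w)=0$, modulo $\mathcal G$.

For every $\epsilon\ge0$, differentiating the action along a solution gives
$$\kappa(z)=E(z)+\iint\chi_\epsilon\,(\partial_sh)(\lambda,s,t,w)\,ds\,dt.\tag{5}$$

The *shadow* of $z$ is
$$\operatorname{sh}(z)=(\lambda,w)\in\mathcal X=\mathbb R^k\times L^2\big(\mathbb R\times I,\,e^{-|s|}ds\,dt;\,\mathbb R^n\big).$$
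Since $\iota$ is bounded, convergence of shadows means convergence of $\lambda$ together with $L^2_{\rm loc}$ convergence of $w$. The constraint and the last term of (5) pass to the limit under such convergence.

Suppose that $\lambda$ is bounded and $\kappa$ is bounded above. By (5) and Lemma 2, $E$ is then bounded and $\kappa$ takes finitely many values, uniformly in $\epsilon$. For such sequences we may therefore assume that $\kappa$ and the limits $x^\pm$ are constant.

**Definition.** Let $\mathfrak p_\nu\to\mathfrak p$ within a family, or let $\mathfrak p_\nu=\mathfrak p\#_{R_\nu}\mathfrak p'$ with $R_\nu\to\infty$. Let $z_\nu$ be solutions of $\mathfrak p_\nu$ with bounded parameters, limits $x^\pm$, and $\kappa(z_\nu)=\kappa$. We say that $z_\nu$ *converges to a chain* if there is a finite sequence of solutions, with matching limits and leading from $x^-$ to $x^+$, such that:

1. It contains a *main piece* solving $\mathfrak p$, and in the second case another solving $\mathfrak p'$. Their shadows are the limits of the shadows of $z_\nu$, recentred at $-R_\nu$ and $R_\nu$ in the second case.
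2. Every other piece is a nonconstant trajectory of one of the end equations, and so has $\kappa>0$.
3. The sum of $\kappa$ over all pieces is at most $\kappa$.

### Standard results at fixed $\epsilon\ge0$

We use the usual Fredholm, compactness and gluing theorems in the following form. For strips see [Fl, Oh, MS]. For instantons see [Do, Chapters 3–5], [K, §3] and [KM, §3].

**(S1)** Finite-energy solutions are smooth, up to gauge, and converge exponentially to chords. Those with given limits and given $\kappa$ form the zero set of a smooth Fredholm section, of index $\operatorname{ind}+k-l$, over a Banach manifold.

**(S2)** For fixed $\epsilon$, every sequence as in the Definition has a subsequence converging to a chain of solutions at that $\epsilon$. If the main pieces carry all of $\kappa$, the convergence is *strong*. This means convergence in the Banach manifold or, in the second case, that the Sobolev distance to the spliced main pieces tends to zero. For $\epsilon>0$, the same holds in the presence of additional holonomy perturbations and changes of metric that tend to zero.

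**(S3)** Take relatively compact open subsets of regular solution spaces of $\mathfrak p$ and $\mathfrak p'$, with a matching limit. For large $R$, their product embeds as an open set of regular solutions of $\mathfrak p\#_R\mathfrak p'$. The embedding approaches the splicing map uniformly as $R\to\infty$. A sequence converging strongly to a point of the product eventually lies in the image.

Two comments explain why these theorems cover our problems. First, the right side of (3) has the properties of holonomy perturbations on which their proofs rely. It is uniformly bounded, Lipschitz in $L^p$, and smooth on Sobolev spaces. It converges in $L^p_{\rm loc}$ when connections converge locally uniformly away from finitely many points. Second, the parameters and constraints add only finite-rank terms supported on a fixed finite cylinder, and splicing leaves these unchanged. There are no gluing parameters, since critical points have trivial stabilizer.

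### Degree

Let $Z$ be a compact open subset of the zero set of a Fredholm section $\mathcal F$ of index zero. Choose sections $\sigma_1,\dots,\sigma_j$ spanning the cokernels along $Z$. Near $Z$, the solutions of $\mathcal F=\sum b_i\sigma_i$ with $b\in\mathbb R^j$ form a $j$-manifold $\widetilde Z$. The local mod 2 degree of $b:\widetilde Z\to\mathbb R^j$ along $Z$ is the usual degree $\deg Z\in\mathbb F_2$.

This degree is constant in families in which the sets $Z$ form a compact open subset of the total zero set. It counts the nearby zeros of any small transverse perturbation. It is unchanged by adding parameters $\lambda'$ together with equations $G\lambda'=0$, where $G$ is invertible.

It is also multiplicative under gluing. For $\epsilon>0$, choose the $\sigma_i$ to be supported in a finite cylinder, and to depend only on the restriction of the connection to that cylinder. This is possible for two reasons: compactly supported sections are dense, and restrictions to a long cylinder have trivial stabilizer, so a section extends equivariantly using a slice and a bump function.

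The $b_i$ are then further parameters supported on a finite cylinder, and (S3) applies to $\widetilde Z\times\widetilde Z'$. Under the gluing embedding, the parameter map converges uniformly to $b\times b'$. Hence, for large $R$,
$$\deg\{\text{solutions near the splicings of }Z\times Z'\}=\deg Z\cdot\deg Z'.\tag{6}$$

## 5. Compactness as $\epsilon\to0$

We first need a regularity lemma. Its proof is the familiar combination of Wente's inequality with hole filling.

**Lemma 3.** *Let $u\in W^{1,2}_{\rm loc}(\mathbb R\times I,M)$ have boundary traces in $L$. Suppose that $u$ solves (1) almost everywhere, with smooth $s$-dependent coefficients. Then $u$ is smooth.*

*Proof.* We treat boundary points. The interior case is the same without reflection.

Put $v(s,t)=(u(s,t),u(s,1-t))$. This map takes values in $(M\times M^-,\Omega)$, and $v(s,0)\in L$. The expression $\partial_sv+\hat J\partial_tv$ is bounded, where $\hat J=J\oplus(-J)$. Therefore
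$$|dv|^2\le C\,\Omega(\partial_sv,\partial_tv)+C.$$

Since $\Omega|_L=0$, coordinates adapted to $L$ and a partition of unity give a finite sum
$$\Omega=\sum f_i\,dp_i\wedge dq_i$$
in which one function of each triple $(f_i,p_i,q_i)$ vanishes on $L$. Compose these functions with $v$. Extend the vanishing one oddly across $t=0$, and the other two evenly. The extensions lie in $W^{1,2}\cap L^\infty$, and the density of $f_i\,dp_i\wedge dq_i$ is even. If $e$ is the even extension of $|dv|^2$, then
$$e\,ds\wedge dt\le C\,ds\wedge dt+C\sum f_i\,dp_i\wedge dq_i,\qquad |df_i|^2+|dp_i|^2+|dq_i|^2\le Ce.$$

Wente's inequality [We, CLMS] states that, on any disc $B$,
$$\Big|\int_Bf\,dp\wedge dq\Big|\le C\|df\|_{L^2}\|dp\|_{L^2}\|dq\|_{L^2}$$
for $p,q\in W^{1,2}_0(B)$ and $f\in W^{1,2}\cap L^\infty(B)$.

Fix a centre, and put $D(\rho)=\int_{B_\rho}e$. Subtract from $p_i$ and $q_i$ their means on $B_{2\rho}\setminus B_\rho$, and multiply them by a cutoff supported in $B_{2\rho}$ and equal to one on $B_\rho$. Wente's inequality on $B_{2\rho}$ and Poincaré's inequality on the annulus give
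$$D(\rho)\le C\rho^2+C\big(D(2\rho)-D(\rho)\big)+CD(2\rho)^{3/2}.$$
For small $\rho$, locally uniformly in the centre, this yields $D(\rho)\le\theta D(2\rho)+C\rho^2$ with $\theta<1$. Iteration and Morrey's lemma show that $v$ is continuous.

Now choose coordinates in which $L=\mathbb R^m\subset\mathbb C^m$, and $\hat J=i$ at the point in question. For a cutoff $\varphi$ with small support, $(\partial_s+\hat J\partial_t)(\varphi v)$ is bounded, and $\hat J-i$ is uniformly small on the support. The Calderón–Zygmund inequality on the half-plane, with a Neumann series converging in both $L^2$ and $L^4$, gives $\varphi v\in W^{1,4}$. Elliptic regularity [MS, Appendix B.4] completes the proof. ∎

### The Narasimhan–Seshadri projection

This projection was used for the same purpose in [D3]. Let $m\mapsto\alpha(m)$ be a local smooth section of the flat connections over $M$. Complex gauge transformations of determinant one act on connections by conjugating their $\bar\partial$-operators. By Hodge theory and irreducibility, the map
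$$(\xi,m)\longmapsto e^\xi\cdot\alpha(m),\qquad \xi\in W^{1,4}(\Sigma,\operatorname{ad}Q\otimes\mathbb C),$$
into the $L^4$ connections has invertible derivative at $\xi=0$. A complex gauge orbit contains at most one unitary orbit of flat connections [Do2].

Thus $\pi_g(e^\xi\cdot\alpha(m))=m$ defines a $\mathcal G_0(\Sigma)$-invariant map $\pi_g:\mathcal U\to M$. Here $\mathcal U$ is the set of connections within a small fixed $L^4$-distance of a flat connection. The map is smooth in $(g,\alpha)$, and one set $\mathcal U$ works for a compact family of metrics.

The derivative $d\pi_g$ conjugates the $(0,1)$-part of a form by $e^{-\xi}$ and then takes the harmonic projection at $\alpha(m)$. Since $W^{1,4}\subset C^0$, we obtain the following.

**(P)** We have $d\pi_g\circ *=J\circ d\pi_g$. The $L^2$ operator norm of $d\pi_g$ and the derivative $\partial_g\pi_g$ are bounded on $\mathcal U$. As $\alpha$ approaches a flat connection in $L^4$, the operator $d\pi_g$ converges in norm to the harmonic projection, and $\partial_g\pi_g\to0$.

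The last assertion holds because $\pi_g(\alpha)=[\alpha]$ for flat $\alpha$, independently of $g$.

**Proposition 4.** *Let $\epsilon_\nu\to0$, and let $a_\nu$ solve (3) with bounded energy. Suppose that the coefficients are translates of those of a sequence of problems as in the Definition, with bounded parameters, and that they converge on compact sets. Then a subsequence of $w_\nu$ converges in $C^0_{\rm loc}(\mathbb R,L^2(I))$ to a smooth solution $u$ of the limiting equation (1). For each bounded interval $S$,*
$$\iint_{S\times I}|\partial_su|^2\le\liminf_\nu\iint_{S\times I}\|\partial_s\alpha_\nu\|^2_{L^2(\Sigma)}.\tag{7}$$

*Proof.* **The limit.** Gauge invariance of $\iota$ and the first equation of (3) give
$$|dw_\nu|\le C\big(\|\partial_s\alpha_\nu\|_{L^2(\Sigma)}+1\big).$$
A subsequence therefore converges weakly in $W^{1,2}_{\rm loc}$ to a map $u$. We may assume that it also converges in $C^0_{\rm loc}(\mathbb R,L^2(I))$ and almost everywhere, and that the boundary traces converge almost everywhere.

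By (4), we may further assume that
$$\|F_{\alpha_\nu(s,t)}\|_{L^2(\Sigma)}\to0\ \text{ for a.e. }(s,t),\qquad \|F_{a_\nu(s)}\|_{L^2(N)}\to0\ \text{ for a.e. }s.$$
In dimensions two and three, an $L^2$ curvature bound gives weak $W^{1,2}$ compactness modulo gauge [U]. Hence, almost everywhere, the $L^4$-distance from $\alpha_\nu(s,t)$ to the flat connections tends to zero. So $u$ takes values in $M$.

The trace map $W^{1,2}(N)\to L^2(\partial N)$ is compact. Hence, for almost every $s$, the $L^2$-distance from $a_\nu(s)|_{\partial N}$ to the boundary values of flat connections on $N$ tends to zero. So $u$ has boundary values in $L$.

**The equation.** Fix a compact rectangle $W$ in the open strip. For $p\in W$, rescale $B_{\epsilon_\nu}(p)\times\Sigma$ to $B_1\times\Sigma$. The rescaled metrics have uniformly bounded geometry, and the four-dimensional connection satisfies $|F^+|\le C\epsilon_\nu$.

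There is $\hbar>0$ such that, if the Yang–Mills energy of this block is less than $\hbar$, then $\alpha_\nu(p)\in\mathcal U$. Indeed, consider a sequence of such blocks with energy tending to zero. In Uhlenbeck's local Coulomb gauges, the bound on $F^+$ gives interior $W^{1,q}$ bounds for all finite $q$. A subsequence therefore converges modulo gauge, uniformly on a smaller block, to a flat connection.

By (3) and (4), the Yang–Mills energy over a neighbourhood of $W$ is bounded. The points $p$ whose blocks have energy at least $\hbar$ are therefore covered by a bounded number of discs of radius $2\epsilon_\nu$. After passing to a subsequence, there is a finite set $B$ such that
$$u_\nu=\pi_{g_{\nu,s}}(\alpha_\nu)$$
is eventually defined on each compact subset of $W\setminus B$.

By (3), (P) and gauge invariance,
$$\partial_su_\nu+J\partial_tu_\nu=\chi_{\epsilon_\nu}\sum_j\partial_{w_j}h_\nu\;d\pi\big(\nabla\iota_j(\alpha_\nu)\big)+(\partial_s\pi)(\alpha_\nu).$$
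The maps $u_\nu$ are locally bounded in $W^{1,2}$, and converge to $u$ almost everywhere. By (P), the right side is bounded and converges almost everywhere to $\nabla^Mh(u)$. The coefficients $J(u_\nu)$ also converge boundedly almost everywhere. We can therefore pass to the weak limit. Thus $u$ solves (1) almost everywhere, and it is smooth by Lemma 3.

**The energy.** Property (P) gives
$$|\partial_su_\nu|\le C_\nu\|\partial_s\alpha_\nu\|_{L^2(\Sigma)}+\delta_\nu ,$$
where the functions $C_\nu\ge1$ and $\delta_\nu\ge0$ are uniformly bounded and converge almost everywhere to $1$ and $0$. Hence $C_\nu^{-1}\partial_su_\nu$ converges weakly to $\partial_su$ on compact subsets of $W\setminus B$. Apply weak lower semicontinuity along a subsequence realizing the lower limit in (7). Exhausting $S\times I$ proves (7). ∎

**Proposition 5.** *Let $\epsilon_\nu\to0$ with $\epsilon_\nu\ge0$, and let $z_\nu\in\mathcal S_{\epsilon_\nu}(\mathfrak p_\nu)$ be as in the Definition. Then a subsequence converges to a chain of strips. Each piece is a limit of translates of the $w_\nu$.*

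*Proof.* By (S2), we may assume $\epsilon_\nu>0$. Proposition 4 gives the main pieces.

Suppose that some sequence of translations, diverging from all those already chosen, has a nonconstant subsequential limit. Pass to that subsequence and add the limit to our list. By Lemma 2, the energies of nonconstant trajectories of the end equations have a positive lower bound. By (7), the process therefore stops. Equations (5) and (7) give condition 3 of the Definition.

It remains to match the limits. Suppose that one piece ends at a chord $x$, and the next begins at a different chord. Fix $\delta>0$ smaller than the $L^2(I)$-distance between any two chords of the relevant Hamiltonian. The paths $s\mapsto w_\nu(s,\cdot)$ are continuous in $L^2(I)$. So there are times $s_\nu$ between the two pieces, diverging from both, with
$$\|w_\nu(s_\nu,\cdot)-x\|_{L^2(I)}=\delta .$$
Since the process has stopped, a subsequence of $w_\nu(s_\nu,\cdot)$ converges to a chord. This contradicts the choice of $\delta$. The same argument matches the two extreme limits with $x^\pm$. ∎

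## 6. Every regular strip has multiplicity one

A *pointed problem* is a pair $(\mathfrak p,z)$, where $z=(\lambda,u)\in\mathcal S_0(\mathfrak p)$ has bijective linearization
$$\mathbf D:\mathbb R^k\oplus W^{1,4}_{TL}(u^*TM)\longrightarrow L^4(u^*TM)\oplus\mathbb R^l .$$
For a closed bounded neighbourhood $U\subset\mathcal X$ of $\operatorname{sh}(z)$, set
$$Z_\epsilon(U)=\{z'\in\mathcal S_\epsilon(\mathfrak p):\ \operatorname{sh}(z')\in U,\ \kappa(z')\le\kappa(z)\}.$$
No condition is imposed on the limits of $z'$.

We say that $U$ *isolates* $z$ if $Z_0(U)=\{z\}$. We call $z'\in Z_\epsilon(U)$ *good* if its shadow is interior to $U$, it has the same limits as $z$, and $\kappa(z')=\kappa(z)$.

**Lemma 6.** *Every sufficiently small $U$ isolates $z$. If $U$ isolates $z$, then:*

1. *the shadows of $Z_\epsilon(U)$ converge uniformly to $\operatorname{sh}(z)$ as $\epsilon\to0$;*
2. *for small $\epsilon$, every element of $Z_\epsilon(U)$ is good;*
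3. *for small $\epsilon$, the set $Z_\epsilon(U)$ is compact and open in the zero set of a Fredholm section of index zero.*

*Proof.* Let $z_\nu\in\mathcal S_0(\mathfrak p)$ have shadows converging to $\operatorname{sh}(z)$, with $\kappa(z_\nu)\le\kappa(z)$. The main piece of a limiting chain is $z$, so it carries all of $\kappa$. By (S2), the convergence is strong. Since $\mathbf D$ is bijective, $z_\nu=z$ eventually. Thus small neighbourhoods isolate $z$.

Now let $z_\nu\in Z_{\epsilon_\nu}(U)$ with $\epsilon_\nu\to0$. The main piece given by Proposition 5 lies in $Z_0(U)$, so it equals $z$. It follows that $\kappa(z_\nu)=\kappa(z)$, that there are no other pieces, and that the limits agree. This proves (1) and (2).

Fix $\epsilon$ for which (2) holds. Openness is then clear, and the index is zero by Lemma 2. For any sequence in $Z_\epsilon(U)$, the main piece given by (S2) again lies in $Z_\epsilon(U)$. It is good, so it carries all of $\kappa$, and the convergence is strong. This proves (3). ∎

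Define the *multiplicity* $m(\mathfrak p,z)$ to be the germ, as $\epsilon\downarrow0$, of the function
$$\epsilon\longmapsto\deg Z_\epsilon(U)\in\mathbb F_2.$$
By part (1), it is independent of the isolating neighbourhood.

**Lemma 7.** *The multiplicity is constant in a family of pointed problems $(\mathfrak p_\theta,z_\theta)$.*

*Proof.* Let $U$ isolate $z_{\theta_0}$, and define $Z_{\epsilon,\theta}(U)$ using $\mathfrak p_\theta$. Apply the proof of Lemma 6 to sequences $(\epsilon_\nu,\theta_\nu)\to(0,\theta_0)$. It gives $\epsilon_1>0$ and a closed neighbourhood $\Theta$ of $\theta_0$ such that all elements of $Z_{\epsilon,\theta}(U)$ are good for $0\le\epsilon\le\epsilon_1$ and $\theta\in\Theta$.

When $\epsilon_\nu=0$, the convergence is strong. By the implicit function theorem, we may therefore take $\Theta$ to be an interval on which $U$ isolates $z_\theta$.

For fixed $\epsilon\le\epsilon_1$, the union of the $Z_{\epsilon,\theta}(U)$ over $\Theta$ is compact and open, exactly as in Lemma 6. Hence their degree is independent of $\theta\in\Theta$. The multiplicity is thus locally constant. ∎

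**Lemma 8.** *Let $(\mathfrak p,z)$ and $(\mathfrak p',z')$ be pointed problems with a matching end and limit. Let $z_R$ be the glued solution given by (S3). For large $R$,*
$$m(\mathfrak p\#_R\mathfrak p',z_R)=m(\mathfrak p,z)\,m(\mathfrak p',z').$$

*Proof.* Choose isolating neighbourhoods $U$ and $U'$. Let $U_R$ consist of the triples $(\lambda,\lambda',w)$ such that
$$(\lambda,w(\cdot-R,\cdot))\in U,\qquad(\lambda',w(\cdot+R,\cdot))\in U'.$$
Let $Z_{\epsilon,R}\subset\mathcal S_\epsilon(\mathfrak p\#_R\mathfrak p')$ consist of the solutions with shadow in $U_R$ and with $\kappa\le\kappa(z)+\kappa(z')$.

Consider a sequence of elements of $Z_{\epsilon_\nu,R_\nu}$, with $\epsilon_\nu\to0$ and $R_\nu\to\infty$. The main pieces $\zeta,\zeta'$ of a limiting chain have shadows in $U$ and $U'$, and
$$\kappa(\zeta)+\kappa(\zeta')\le\kappa(z)+\kappa(z').\tag{8}$$
At least one of the inequalities $\kappa(\zeta)\le\kappa(z)$ and $\kappa(\zeta')\le\kappa(z')$ holds. By isolation it is an equality, and then (8) gives the other inequality. Hence $\zeta=z$ and $\zeta'=z'$, and there are no other pieces.

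Consequently there are $R_0$ and $\epsilon_1$ such that every element of $Z_{\epsilon,R}$ is good for all $R\ge R_0$ and $0\le\epsilon\le\epsilon_1$. Decrease $\epsilon_1$ so that Lemma 6(2) also holds for $U$ and $U'$. As in Lemma 7, for each such $\epsilon$ the degree of $Z_{\epsilon,R}$ is independent of $R\ge R_0$.

Now fix $\epsilon\in[0,\epsilon_1]$, and let $R_\nu\to\infty$. The main pieces given by (S2) again satisfy (8). One of them lies in $Z_\epsilon(U)$ or $Z_\epsilon(U')$, and so is good. By (8), the same is then true of the other. Thus the convergence is strong, with limit in $Z_\epsilon(U)\times Z_\epsilon(U')$. Conversely, solutions near the splicings of this product lie in $Z_{\epsilon,R}$ for large $R$.

For $\epsilon=0$, (S3) now shows that $U_R$ isolates $z_R$ when $R$ is large. For $\epsilon>0$, equation (6) gives
$$\deg Z_{\epsilon,R}=\deg Z_\epsilon(U)\cdot\deg Z_\epsilon(U')$$
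once $R$ is large in terms of $\epsilon$. The left side is independent of $R\ge R_0$, so the identity holds for all $R\ge R_0$. Fixing a large $R$ and letting $\epsilon\downarrow0$ proves the lemma. ∎

By (L), we can perform two operations on problems, smoothly in families.

* *Correction.* Suppose that a smooth strip $u$ satisfies the boundary condition, and solves (1) for large $|s|$. Adding to $h$ a compactly supported term $e(s,t)\cdot w$ makes $u$ solve (1) everywhere.
* *Bordering.* We may introduce parameters $\lambda_i'$, add terms $\lambda'_i\,e_i(s,t)\cdot w$ to $h$, and add linear terms in $\lambda'$ to $c$. We may also add affine constraints vanishing at the given solution. The solution persists at $\lambda'=0$, and its linearization acquires any prescribed finite collection of smooth, compactly supported columns and rows.

**Theorem 9.** *Every pointed problem has multiplicity $1$.*

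*Proof.* **Step 1: null-homotopic strips.** Suppose that the two ends of $\mathfrak p$ agree, and that $u$ is a null-homotopic loop in $\mathcal P$ based at a chord $x$. Then $\operatorname{ind}u=0$, so $k=l$. After translating the parameters, we may write $z=(0,u)$.

Choose a smooth homotopy from $u_0=u$ to $u_1\equiv x$ such that
$$u_\theta(s,t)=u\Big(s\pm\frac\theta{1-\theta},\,t\Big)\qquad\text{for }\pm s\ge K.$$
This prescription is smooth at $\theta=1$ by exponential decay. It extends over $|s|\le K$ because $u$ is null-homotopic. Each $u_\theta$ solves the end equation for $|s|\ge K$.

Define $\mathfrak p_\theta$ by
$$g_{\theta,s}=(1-\theta)g_s+\theta g^-,\qquad h_\theta=(1-\theta)h+\theta h^-+e_\theta\cdot w,$$
$$c_\theta(\lambda,w)=(1-\theta)\big(c(\lambda,w)-c(0,u_\theta)\big)+\theta\lambda .$$
Here $e_\theta$ is the correction that makes $(0,u_\theta)$ a solution, so $e_0=e_1=0$. The linearizations $\mathbf D_\theta$ have index zero. The operator $\mathbf D_0$ is bijective by assumption, and $\mathbf D_1$ is bijective because $x$ is nondegenerate.

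We make the whole path bijective by bordering. Choose columns $B_\theta$, defined on some $\mathbb R^j$, such that $(\mathbf D_\theta,B_\theta)$ is onto for every $\theta$. The kernels form a rank $j$ vector bundle over $[0,1]$. Choose a trivialization $T_\theta$ of it, with values in $\mathbb R^j$.

At $\theta=0$ and $\theta=1$, the projection from the kernel to the new parameters $\lambda'\in\mathbb R^j$ is an isomorphism. At these two values we therefore have $T_\theta=G_\theta\lambda'$, with $G_\theta$ invertible. Extend $T_\theta$ to the whole domain, using these formulas at the endpoints, and add it as $j$ new rows. The resulting operators are all bijective. By density, the rows and columns can be taken smooth and compactly supported, while retaining the form of the rows at the endpoints.

We obtain a family of pointed problems. At its endpoints the new constraints are $G_\theta\lambda'=0$, so the bordering does not change the multiplicity there. By Lemma 7,
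$$m(\mathfrak p,z)=m(\mathfrak p_1,(0,x)).$$

The problem $\mathfrak p_1$ is autonomous, with constraint $\lambda=0$. By (5), its solutions with $\kappa\le0$ have zero energy and are constant. For small $U$, the set $Z_\epsilon(U)$ therefore consists of the constant trajectory at $x$. This trajectory is regular by Lemma 1. The multiplicity is $1$.

**Step 2: the general case.** Let $u$ run from $x^-$ to $x^+$. Choose a smooth strip $\bar u$ from $x^+$ to $x^-$ in the inverse homotopy class, independent of $s$ for large $|s|$. Interpolate the coefficients from $(g^+,h^+)$ to $(g^-,h^-)$, and correct them so that $\bar u$ is a solution. Add columns to make the linearization surjective, and then rows to make it bijective. This gives a pointed problem $(\bar{\mathfrak p},\bar z)$.

The strip obtained by gluing $z$ and $\bar z$ is null-homotopic. Lemma 8 and Step 1 give
$$m(\mathfrak p,z)\,m(\bar{\mathfrak p},\bar z)=1.$$
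Hence $m(\mathfrak p,z)=1$. ∎

## 7. Proofs of the main results

*Proof of Theorem A.* By Lemmas 1 and 2, $\Psi$ is an isomorphism of relatively $\mathbb Z/4$-graded vector spaces. We compare the differentials, and then the continuation maps.

**Step 1: trajectories of low index.** As in [DS], we exclude loss of energy by the index formula.

Consider nonconstant instanton trajectories for $(g_{\epsilon_\nu},h)$, from $x$ to $y$, with $\epsilon_\nu\to0$ and index at most $1$. By (2), their energies are bounded. We may assume that they have a fixed $\kappa>0$ and a fixed index $i\le1$.

Proposition 5 gives a limiting chain of strips. By Lemma 2, its total $\kappa$ is $\kappa-j\tau$ for some integer $j\ge0$, and its total index is $i-4j$. By regularity, each nonconstant strip has index at least $1$. Hence $j=0$. Since $\kappa>0$, some piece is nonconstant. It follows that $i=1$ and that exactly one piece is nonconstant. Therefore:

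* for small $\epsilon$, there are no nonconstant instanton trajectories of index at most $0$;
* as $\epsilon\to0$, the shadows of index one trajectories subconverge, after translation, to index one strips with the same limits and the same $\kappa$.

**Step 2: fixing translations.** Let $u_1,\dots,u_q$ represent the index one strips from $x$ to $y$, modulo translation. They have a common value $\kappa>0$. Add to the autonomous equation the constraint
$$c_i(w)=\iint\beta(s)\,\partial_su_i\cdot(w-u_i)\,ds\,dt,$$
where $\beta\ge0$ is a bump function with $\iint\beta|\partial_su_i|^2>0$. This makes $u_i$ the solution of a pointed problem. Write $Z_{\epsilon,i}$ for the associated set from Lemma 6. By Theorem 9, $\deg Z_{\epsilon,i}=1$ for small $\epsilon$.

We claim that, for small $\epsilon$, each index one instanton trajectory from $x$ to $y$ determines exactly one pair $(i,\sigma)$ for which its translate by $\sigma$ lies in $Z_{\epsilon,i}$. We also claim that $c_i$ is transverse to translation there.

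Suppose that $w_\nu\to u_i$. Since the kernel of $c_i$ is smooth, the functions
$$\sigma\longmapsto c_i\big(w_\nu(\cdot+\sigma,\cdot)\big)$$
converge in $C^1_{\rm loc}$ to a function with a simple zero at $0$. They therefore have a unique zero near $0$, and this zero is simple. Together with Step 1 and Lemma 6(1), this proves existence and transversality.

For uniqueness, suppose that along a sequence $\epsilon_\nu\to0$, two translates of one trajectory lie in $Z_{\epsilon_\nu,i}$ and $Z_{\epsilon_\nu,j}$. Their shadows converge to $u_i$ and $u_j$. Their relative shift is bounded, since otherwise (7) would give $2\kappa\le\kappa$. Hence $i=j$ and the relative shift tends to zero. By the preceding paragraph it is eventually zero. This proves the claim.

**Step 3: the differentials.** Fix a small $\epsilon$, and let $h'\to0$ through regularizing perturbations. By (S2), index one trajectories of the perturbed functional subconverge to a chain of trajectories for $(g_\epsilon,h)$. By Step 1, its nonconstant pieces have positive index. The same index count shows that there is exactly one such piece and no loss of $\kappa$. After translation, the convergence is therefore strong.

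The argument of Step 2 now applies as $h'\to0$. For small $h'$, each perturbed index one trajectory has exactly one translate that is close to some $Z_{\epsilon,i}$ and satisfies $c_i=0$. These translates are precisely the nearby zeros of small transverse perturbations of the sections defining the $Z_{\epsilon,i}$. Thus, in $\mathbb F_2$,
$$\langle\partial_{\rm inst}x,y\rangle=\sum_{i=1}^q\deg Z_{\epsilon,i}=q=\langle\partial_{\rm symp}x,y\rangle .$$
There are finitely many pairs $(x,y)$, so a single $\epsilon_0$ works for all of them.

**Step 4: continuation maps.** Take two regular pairs. Concatenating their lists of holonomy functions, we may assume that they use the same $\iota$. Join them by a problem with $k=l=0$ whose symplectic solutions are all regular. Its finitely many index zero solutions define the symplectic continuation map, and each gives a pointed problem.

In a limiting chain, the main piece has index at least $0$, and every other piece has index at least $1$. The count in Step 1 therefore shows that, for small $\epsilon$, there are no instanton solutions of negative index. It also shows that the index zero instanton solutions form the disjoint union of the sets $Z_\epsilon$ of these pointed problems. Each such set has degree $1$ by Theorem 9. After a small regularizing perturbation, as in Step 3, the instanton and symplectic continuation maps have the same matrix.

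Finally, fix $(g,h)$ and a small $\epsilon$. There are no nonconstant trajectories of index at most $0$ for $(g_\epsilon,h)$, and the constant trajectories are regular. By (S2) and (2), continuation along a sufficiently small variation of $\epsilon$ and $h'$ is the identity on generators. The isomorphism on cohomology is thus independent of small $h'$ and locally constant in $\epsilon$. Since $(0,\epsilon_0)$ is connected, it is independent of $\epsilon$. ∎

*Proof of Corollary B.* Theorem A gives the graded isomorphism on cohomology. If the regular Hamiltonian $h$ is split, then $\Psi$ is an isomorphism onto the quilted complex itself. In general, composing $\Psi$ with a symplectic continuation map gives a graded quasi-isomorphism to the quilted complex of any regular split datum.

An isomorphism of triples $(Y,f,Q)$ carries all our choices to choices of the same kind, and commutes with $\Psi$. This is the chain-level naturality required in [D1]. The decomposition associated with $f$ is unique up to isotopies carrying fibres to fibres, and these act by continuation maps in both theories. The last assertion of Theorem A therefore gives naturality on cohomology. ∎
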